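\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\bf Proof: }}{\ q.e.d.\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bx}{\mathbf x}
\newcommand{\bL}{\mathbf L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\s}[1]{\mathsf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
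\DeclareMathOperator{\Lk}{Lk}

\title{Cutting and Pasting of Concentrated Instantons\\ and Wall-Crossing for Embedded Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Neighborhoods of Reducible Instantons}
This paper contains a local theorem and an application. The local theorem concerns the neighborhood of a reducible ideal instanton in the Uhlenbeck compactification. Jumps of Donaldson invariants are integrals over the links of such instantons. They are hard to compute because any number of bubbles may be present, and the bubbles may collide. Chen \cite{Ch} handles the collisions by resolving the bubble tree compactification. Feehan and Leness \cite{FL} handle them by controlling the overlaps of gluing maps.

We allow the connections to be singular along an embedded surface, in the sense of Kronheimer and Mrowka \cite{KM1,KM2}. Two more kinds of bubbles then move along the surface, and an ordinary instanton which reaches the surface can split into one of each kind. We do not describe the resulting neighborhoods, and we use no gluing theorem. Instead we show that their equivariant integrals make sense for every closed 4-manifold, surface and line bundle (\S3), and that they are invariant under cutting and pasting (\S4).

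The reason for the invariance is the following. In a neck containing many disjoint bands, a bounded number of bubbles must leave some band empty. Over an empty band, three copies of the neck can be rotated into one another. So the alternating sum over all the ways of regluing the bands cancels.

Several ingredients come from earlier work. The rotation is Bauer's device in his connected sum theorem \cite{Ba}. Thickened moduli spaces and small eigenvalues go back to Taubes \cite{Ta}. The passage from cutting and pasting to bordism follows \cite{KKNO}, and the use of bordism to produce universal series follows \cite{EGL}. We determine these series from vanishing statements, as G\"ottsche \cite{Go} and Nakajima--Yoshioka \cite{NY} do.

\subsection{Wall-Crossing Formula for Pairs with $b^+=1$}
Let $X$ be a closed connected oriented smooth 4-manifold with $b^+=1$. Kotschick and Morgan \cite{KoM} conjectured, for simply connected $X$, that the wall-crossing terms of the Donaldson invariants are polynomials in the wall class and the intersection form, with homotopy invariant coefficients. This is the main theorem of \cite{Ch}. It is derived from a gluing hypothesis in \cite{FL}, and \cite{Le} treats two bubbles. Assuming it, G\"ottsche \cite{Go} expressed the terms through modular forms; his formula was proved for projective surfaces in \cite{GNY}. For $b_1>0$, Mu\~noz \cite{Mu} computed the first two levels on certain algebraic surfaces, and Mari\~no and Moore \cite{MM} obtained the general formula by physical arguments.

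For singular connections, Mochizuki \cite{Mo} has transition formulas for parabolic sheaves on projective surfaces. Tan \cite{Tan} and Korpas \cite{Ko} have proposed wall-crossing formulas from the $u$-plane integral, in a parametrization which we do not attempt to match. We prove the Kotschick--Morgan statement for singular connections, with a closed formula for all instanton and monopole numbers.

Let $\Sigma=\bigsqcup\Sigma_i\subset X$ be a union of closed connected oriented surfaces, possibly empty, with Euler numbers $\chi_i$. Fix rational holonomy parameters $\alpha_i\in(0,\frac12)$ and a first Chern class $c\in H^2(X;\Z)$. The moduli spaces are indexed by $n=(k,l)$, where $k$ is the instanton number and $l=(l_i)$ are the monopole numbers. Reductions are labelled by $e\in H^2(X;\Z)$ and signs $\epsilon=(\epsilon_i)$. Put
$$
\xi=c+2e,\qquad \check\xi=\xi+2\sum_i\epsilon_i\alpha_i[\Sigma_i].
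$$
The wall is $\check\xi\cdot\omega=0$, where $\omega$ is the period point. When $\check\xi\cdot\omega$ increases through zero, the link of the reducibles defines a wall-crossing term $\delta^n_{e,\epsilon}$. It is a function of monomials in $h\in H_2(X)$, a point $x\in X$ and points $x_i\in\Sigma_i$. The definitions are recalled in \S2.

We need the following series in $q$, where the sums run over $m\in\Z$ and a prime denotes $R\,\partial/\partial R$:
\begin{gather*}
\Theta_0(R)=\sum(-1)^mq^{4m^2}R^{2m},\qquad
\Theta_1(R)=\sum(-1)^mq^{(2m+1)^2}R^{2m+1},\\
\theta_2=\sum q^{(2m+1)^2},\qquad \theta_3=\sum q^{4m^2},\qquad \theta_4=\Theta_0(1),\\
f=\frac{\theta_2\theta_3}{2},\qquad U=-\frac{\theta_2^4+\theta_3^4}{4f^2},\qquad
T=\frac{\Theta_0''(1)}{8f^2\theta_4}.
\end{gather*}
For a variable $y$, let $R^+=y^{1/2}q+O(q^3)$ and $M^+=\frac1{2q}+O(q)$ be the unique such solutions of
\begin{equation}\label{curve}
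\frac{\Theta_1(R)}{\Theta_0(R)}=-y^{-1/2},\qquad M^2=y+y^{-1}-U,
\end{equation}
and let $R^-=-1/R^+$, $M^-=-M^+$. Write $R_i=R^{\epsilon_i}(y_i)$, $M_i=M^{\epsilon_i}(y_i)$ and $y^l=\prod y_i^{l_i}$. Let $J=H^1(X;\R)/H^1(X;\Z)$, with a fixed orientation, and let $\psi\in H^1(J)\otimes H^1(X)$ be twice the Chern class of the Poincar\'e bundle. The signature of $X$ is $\sigma$.

\begin{theorem}\label{main}
For every such pair $(X,\Sigma)$ and every $(e,\epsilon)$ defining a wall,
\begin{multline*}
\sum_ny^l\,\delta^n_{e,\epsilon}\Big(\exp\big(h+px+\sum_ip_ix_i\big)\Big)\\
=(-1)^{e^2}\operatorname{Coeff}_{q^0}\Big[q^{-\xi^2}\theta_4^{\sigma+8}f^{b_1-3}
\exp\Big(-\frac{\xi\cdot h}{2f}+Th^2+Up\Big)\prod_i\Delta_i
\int_J\exp\big(\tfrac12\psi^2\zeta/[X]\big)\Big],
\end{multline*}
where
\begin{align*}
\Delta_i&=R_i^{-\xi\cdot\Sigma_i}\Big(\frac{\Theta_0(R_i)}{\theta_4}\Big)^{\Sigma_i^2}(2M_i)^{-\chi_i/2}
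\exp\Big(\frac{h\cdot\Sigma_i}{2f}\,\frac{\Theta_0'(R_i)}{\Theta_0(R_i)}-p_iM_i\Big),\\
\zeta&=\frac f{\theta_4^8}\Big(2\xi+q\frac d{dq}\Big(\frac h{2f}+\sum_i[\Sigma_i]\log R_i\Big)\Big).
\end{align*}
This holds for one of the two homology orientations; the other changes the overall sign. If $b_1=0$ the integral over $J$ is $1$.
\end{theorem}

\begin{corollary}[Kotschick--Morgan for pairs]
The wall-crossing terms depend on $(X,\Sigma)$ only through the oriented cohomology ring of $X$ and the classes and genera of the $\Sigma_i$. They do not depend on the metric at which the wall is crossed, or on the $\alpha_i$. If $b_1=0$ they are polynomials in $\xi\cdot h$, $h^2$ and the $h\cdot\Sigma_i$.
\end{corollary}

Nothing is assumed about the fundamental groups of $X$ and $X\setminus\Sigma$. For $\Sigma=\emptyset$ the formula is that of G\"ottsche and Mari\~no--Moore, and we recover it along the way. What is new is the contribution of the surface. The second equation in (\ref{curve}) is the Seiberg--Witten curve, whose appearance is expected from the theory of surface defects (\cite{Br}, \cite{GMN}). We do not treat irrational $\alpha_i$, non-orientable surfaces, or insertions of odd-dimensional homology classes.

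\section{Background}

Cohomology is Alexander--Spanier cohomology, with rational coefficients unless stated otherwise. On $X$ and $\Sigma_i$ we identify homology and cohomology by Poincar\'e duality. The Euler number of $X$ is $\chi$.

\step{Singular connections.}
We follow \cite{KM1} and \cite[\S2]{KM3}. Regard $X$ as an orbifold whose local group along $\Sigma_i$ is cyclic, of order divisible by the denominator of $\alpha_i$. Metrics, connections and sections are smooth in the orbifold sense, so local analysis takes place on a cyclic cover. Let $N_i$ be the orbifold line bundle with $c_1=\alpha_i[\Sigma_i]$, trivialized off $\Sigma_i$. Our bundles $E$ are obtained from an ordinary $U(2)$-bundle, split as $K_1\oplus K_2$ near $\Sigma_i$, by replacing it there with $K_1N_i\oplus K_2N_i^{-1}$. Given the determinant, they are classified by the {\it charge} $n=(k,l)$, where
$$
k=c_2-\tfrac14c_1^2,\qquad l_i=-\tfrac12\big(c_1(K_1)-c_1(K_2)\big)[\Sigma_i].
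$$
Connections induce a fixed connection on $\det E$, and gauge transformations have determinant one. We write $F_A$ for the trace-free curvature and $D_A=d_A^*\oplus d_A^+$. Put $d(n)=4k+2\sum l_i$ and $\kappa(n)=k+2\sum\alpha_il_i$. The index and Chern--Weil formulas are
\begin{equation}\label{index}
\operatorname{ind}D_A=2d(n)-\tfrac32(\chi+\sigma)+\sum\chi_i,\qquad
\frac1{8\pi^2}\int\tr F_A^2=\kappa(n)-\sum\alpha_i^2\Sigma_i^2 .
\end{equation}
The reduction $(e,\epsilon)$ is $E=L_1\oplus L_2$, where $L_1$ and $L_2$ are the ordinary line bundles with classes $c+e$ and $-e$, twisted by $\prod N_i^{\epsilon_i}$ and $\prod N_i^{-\epsilon_i}$. Thus $c_1(L_1L_2^{-1})=\check\xi$, $k=-\xi^2/4$ and $l_i=-\epsilon_i\xi\cdot\Sigma_i/2$. Exchanging the summands replaces $(e,\epsilon)$ by $(-c-e,-\epsilon)$.

A {\it configuration} $\bx$ is a finite set of points $x\in X$ with nonzero integral charges $(k_x,l_x)$, such that
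\begin{equation}\label{cone}
k_x\ge0,\qquad k_x+l_x\ge0,\qquad l_x=0\text{ if }x\notin\Sigma .
\end{equation}
Each point has $\kappa_x\ge\kappa_0:=\min\{1,2\alpha_i,1-2\alpha_i\}$. It has $d\ge2$, and $d\geq 4$ if it lies off $\Sigma$. So the compact space $F_n$ of configurations of total charge $n$ has dimension at most $d(n)$.

An ideal connection of charge $n$ is a pair $(A,\bx)$ whose charges add up to $n$. A sequence converges to $(A,\bx)$ if three things hold: its configurations accumulate only at $\bx$; its connections converge smoothly to $A$ away from $\bx$, up to bundle isomorphism; and its total charge in a small ball about each point of $\bx$, relative to the boundary, is eventually that of the limit. The space $\Mbar_n(g)$ of ideal instantons for a metric $g$ is compact and metrizable. By (\ref{index}), its lower strata have formal codimension at least two.

\step{Orientations.}
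The line $\det D_A$ is orientable over the space of connections modulo gauge (\cite{Do}, \cite{KM1}). Suppose that two connections, possibly on different bundles, are identified outside a compact subset of an open set $W$. Suppose also that $W$ has an almost complex structure for which $\Sigma\cap W$ is a complex curve. Over $W$ both operators deform to the complex linear operator $\bar\partial^*+\bar\partial$. Excision (\cite{Do}, \cite[\S7.1]{DK}) then identifies the orientations of the two determinant lines. This identification is transitive, continuous in families, and unchanged if $W$ is enlarged.

Take $W$ to be a union of small balls, where the complex structures form a connected set. This transports an orientation from one bundle to all bundles with the same determinant, and we always use this convention. It does not depend on the orientation of $\Sigma$. Indeed, reversing $\Sigma_i$ conjugates the complex structure, and the complex index $4k+2l$ added in a ball is even.

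At a reduction, $D_A$ is the sum of the scalar operator $d^*\oplus d^+$ and a complex linear operator on $L_1L_2^{-1}$. So a homology orientation determines an orientation $o(e,\epsilon)$. We orient the moduli spaces by $o(0,+)$.

\begin{lemma}\label{sign}
$o(e,\epsilon)=\sgn(e,\epsilon)\,o(0,+)$, where $\sgn(e,\epsilon)=(-1)^{e^2}\prod_i\epsilon_i^{\xi\cdot\Sigma_i+\chi_i/2}$.
\end{lemma}
\begin{pf}
Suppose that two reductions agree outside an almost complex open set $W$. Over $W$ the off-diagonal operator deforms to the sum of the Dolbeault operators of $L=L_1L_2^{-1}$ and $L^{-1}$. The complex structures coming from $W$ and from $L$ agree on the first summand and are opposite on the second. So the two orientations differ by the parity of the change in the Dolbeault index of $L^{-1}$. This index is that of the ordinary line bundle with class $-\xi-\sum_{\epsilon_i=+}[\Sigma_i]$.

To pass from $(0,+)$ to $(e,+)$, let $W$ be a neighborhood of a surface dual to $e$ and transverse to $\Sigma$. By Riemann--Roch the change is congruent to $e\cdot c_1(W)\equiv e^2$ modulo $2$. To change $\epsilon_i$, let $W$ be a neighborhood of $\Sigma_i$. The change is then the index of a line bundle of degree $-\xi\cdot\Sigma_i$ on $\Sigma_i$, which is $-\xi\cdot\Sigma_i+\chi_i/2$.
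\end{pf}

\step{Integration and the $\mu$-map.}
A {\it stratified family} of dimension $d$ over a manifold $B$ is a locally compact metrizable space $N$ with a map $\pi:N\to B$ and a finite filtration by closed sets. The successive differences must be manifolds submersed to $B$. The open one, $N^\circ$, has oriented fibers of dimension $d$, and the others have fibers of dimension at most $d-2$. Then $R^j\pi_!\Q=0$ for $j>d$, and $R^d\pi_!\Q$ is the same for $N$ and $N^\circ$. Hence there is an integration along the fibers,
\begin{equation}\label{trace}
R\pi_!\Q\to R^d\pi_!\Q[-d]\to\Q[-d].
\end{equation}
It is compatible with base change, products and open inclusions. Suppose that the zero set of a section of an oriented vector bundle is itself stratified, with open stratum cut out transversally in $N^\circ$. Then integration over it is integration against the Thom class, since this can be checked on the open strata.

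Let a locally compact metrizable space $Y$ parametrize a continuous family of ideal connections, with $F^+$ and the energy bounded. Let $\mathcal Z\subset Y\times X$ be the closed set of bubble points. Suppose that there is a universal $SO(3)$-bundle off $\mathcal Z$, as there is when the connections are irreducible. Undoing the twists by $N_i$ gives classes $-p_1/4$ and $-\frac12(c_1K_1-c_1K_2)$ off $\mathcal Z$.

\begin{lemma}\label{mu}
These classes have extensions $\mathbf k\in H^4(Y\times X)$ and $\mathbf l_i\in H^2(Y\times\Sigma_i)$ which are natural in $Y$. Suppose that $Y$ is compact and that the underlying connections form a continuous family over all of $X$. Then the extensions are the classes of that family plus the classes of the cycles $\sum k_xx$ and $\sum_{x\in\Sigma_i}l_xx$.
\end{lemma}
\begin{pf}
We construct $\mathbf k$; the construction of $\mathbf l_i$ is the same on $\Sigma_i$. Give the manifold $X$ a smooth metric for which $\Sigma$ is totally geodesic.

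We first find an open set $W\supset\mathcal Z$ whose fibers $W_y$ are disjoint unions of small convex sets. Start with the open set of $(y,x)$ such that the open $\delta$-ball about $x$ has energy greater than $4\pi^2\kappa_0$, bubbles included. Each fiber is covered by a bounded number of $2\delta$-balls, hence by disjoint balls of radius $O(\delta)$. Repeatedly adjoin to each fiber the short geodesics joining two points of one component. Each step preserves openness and stays within those balls. Let $W$ be the union.

Fix a cocycle for $-p_1/4$ off $\mathcal Z$, pulled back by a classifying map. For $Y'\subset Y$ open, call a cocycle on $Y'\times X$ {\it correct} if it has two properties. It agrees with the fixed cocycle near the complement of $W$. On each component of each $W_y$, its relative integral is that of the bundle obtained by inserting the charges at the bubble points of $y$. Correct cocycles exist near any $y_0$: remove small balls about the bubbles of $y_0$, and fill them in with the appropriate charges for all nearby $y$.

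Let $\mathcal C^j$ be the sheaf on $Y$ of $j$-cochains supported in $W$. These sheaves are soft. The stalks of their cohomology sheaves are $H^j_c(W_y)$, which vanish for $j<4$. Hence
$$
0\to\mathcal C^0\to\cdots\to\mathcal C^3\to d\,\mathcal C^3\to0
$$
is an exact sequence of soft sheaves, and it remains exact on global sections. The correct cocycles form a torsor under $d\,\mathcal C^3$. So a global one exists and is unique up to a coboundary. Two choices of $W$ are compared through their intersection. Pulling back preserves correctness, which gives naturality. The sum in the last assertion is represented by a correct cocycle.
\end{pf}

Set $\mu(h)=\mathbf k/h$, $\mu(x)=\mathbf k/x$ and $\mu(x_i)=\mathbf l_i/x_i$. Suppose that $\Mbar_n(g)$ has no reducible point and that $H^2_A=0$ throughout. Then it is a stratified space, and the invariants are $\Psi_n(g)(z)=\int\mu(z)$ for monomials $z$.

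These agree with the intersection numbers of \cite[\S9.2]{DK} and \cite{KM1} where the latter are defined. Indeed, the cocycle $\mathbf k/S$ is the usual one wherever $W_y$ misses the cycle $S$. So its class is supported on the geometric representative together with the set where $W_y$ meets a neighborhood of $S$. For small $\delta$, the dimension count which makes the intersection finite shows that these supports meet only at the points counted.

\step{Wall-crossing terms.}
Let $F$ be a compact subset of a locally compact space $N$, with $N\setminus F$ stratified. Choose a compactly supported function $\beta$ equal to $1$ near $F$. It defines a class $[d\beta]\in H^1_c(N\setminus F)$. The pairing of a class $\gamma$ with the link of $F$ is $\langle\gamma,\Lk F\rangle=-\int[d\beta]\gamma$.

Let $b^+=1$ and let $g_t$ be a generic path of metrics. A reduction with $\check\xi\ne0$ occurs in $\bigcup_t\Mbar_n(g_t)$ when $\check\xi\cdot\omega(g_t)=0$, and these zeros are simple. The reducibles then form a copy of $J\times F_{n'}$, where $n'$ is $n$ minus the charge of the reduction. By the generic metrics theorem (\cite{FU}, \cite[\S4.3]{DK}, \cite{KM1}), the parametrized moduli spaces are cut out transversally at each irreducible connection which is not flat and whose adjoint holonomy does not lie in $O(2)$.

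Neither exception occurs near our reducibles. The limiting curvature is nonzero, and a parallel line field in the adjoint bundle would converge to the diagonal one and so be trivial. Hence
$$
\delta^n_{e,\epsilon}(z)=\langle\mu(z),\Lk(J\times F_{n'})\rangle
$$
is always defined. We order the summands so that $\check\xi\cdot\omega$ is increasing. Suppose that the invariants are defined at the ends of the path and that transversality holds at all irreducible points. Then the sum of the classes $[d\beta]$ over the two ends and all reducibles vanishes. Therefore $\Psi_n(g_1)-\Psi_n(g_0)$ is the sum of the terms $\delta^n_{e,\epsilon}$ met along the path.

\section{Thickened Moduli Spaces, Their Topological and Smooth Structures}

In \S3 and \S4 the Betti numbers of $X$ are arbitrary, and $X$ and each $\Sigma_i$ may be disconnected or empty.

\subsection{The Equations}
Fix a bundle $E_0=L_1\oplus L_2$ and a diagonal connection $A_0$ with curvature $F_0$. We do not assume that $F_0^+=0$. From now on charges are measured relative to $E_0$ and summed over components.

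Let $A$ be a connection on a bundle $E$ with $\det E=\det E_0$. The real multiples of the isometries $E_0\to E$ of determinant one form a real $4$-plane bundle $\mathbf H(E_0,E)$. For a section $\Phi$ we normalize $\Phi^*\Phi=|\Phi|^2$, and define the gauge invariant field $w=(b,r)$ by
$$
|\Phi|^2=1+2r,\qquad \Phi^*\nabla\Phi=dr+b,\qquad b\in\Omega^1(\mathfrak{su}(E_0)).
$$
Where $\Phi\ne0$, the isometry $\Phi/|\Phi|$ pulls $A$ back to $A_0+b/|\Phi|^2$. So there $w$ determines $(A,\Phi)$ up to gauge. We call $(A_0,1)$, where $w=0$, the {\it vacuum}.

Given a {\it source} $\eta=(\eta_2,\eta_0)\in\Omega^+(\mathfrak{su}(E_0))\oplus\Omega^0(\mathbf H(E_0,E_0))$, consider
\begin{equation}\label{eq}
F_A^+=\Phi(F_0^++\eta_2)\Phi^*,\qquad \nabla^*\nabla\Phi=\Phi\eta_0 .
\end{equation}
Where $\Phi\neq0$ this says $\mathfrak F(w)=\mathfrak m(w)\eta$, with $\mathfrak m(w)\eta=(|\Phi|^4\eta_2,|\Phi|^2\eta_0)$ and
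\begin{equation}\label{semi}
\mathfrak F(w)=\big(\Phi^*F_A^+\Phi-|\Phi|^4F_0^+,\ \Phi^*\nabla^*\nabla\Phi\big)
=\big(d_{A_0}^+b,\ d_{A_0}^*b+\Delta r\big)+\cdots.
\end{equation}
The dots stand for a smooth pointwise function of $(b,r,dr)$ vanishing at $0$. So (\ref{semi}) is a semilinear elliptic system, of first order in $b$ and second order in $r$.

An element $z\in S^1$ acts by $\Phi\mapsto\Phi\operatorname{diag}(z^{-1/2},z^{1/2})$; the sign ambiguity is a gauge transformation. It acts on $w$ and $\eta$ with weight $0$ on the diagonal part and weight $1$ on $L_1L_2^{-1}$.

A {\it band} is an open subset of $X$ consisting of three copies of $Y\times(\text{interval})$, where $Y$ is a closed hypersurface transverse to $\Sigma$. Bands are needed only in \S4.2.

\begin{definition}\label{system}
A {\it system} consists of the following $S^1$-equivariant data.
\begin{enumerate}
\item Finite-dimensional representations $V,V'$ with weights $0$ and $1$, and a linear map $\iota$ from $V$ to the sources.
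\item Bands $B_1,\dots,B_m$, where $m\ge0$, and cut-off functions $\beta_j$ with disjoint supports, equal to $1$ near $\overline{B_j}$.
\item Sources $Q_j(w,v)$, $v\in V$, supported in a fixed compact subset of $B_j$, with $Q_j(0,0)=0$. The value at a point is a smooth function of the point, of $v$, and of the values of $(b,r,dr)$ at the three corresponding points.
\item Linear maps $\ell_s(w,v)\in V'$, given on $w$ by smooth kernels and depending smoothly on $s\in[0,\frac12]^m$.
\item A smooth function $\varphi:\R\to[0,\frac12]$ vanishing on $[\kappa_0/2,\infty)$.
\end{enumerate}
Its equations are (\ref{eq}) together with
\begin{equation}\label{eq2}
\eta=\iota v+\sum_js_jQ_j(w,v),\qquad \ell_s(w,v)=0.
\end{equation}
Let $\cD_s$ be their linearization in $(w,v)$ at $(0,0)$. We require that every $\cD_s$ be surjective, with no nonzero invariant vector in its kernel. The system is {\it rigid} if every $\cD_s$ is bijective.
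\end{definition}

For an ideal connection $(A,\bx)$ we always take
$$
s_j=\varphi(m_j),\qquad m_j=\frac1{8\pi^2}\int\beta_j\,(\tr F_A^2-\tr F_0^2)+\sum_{x\in\bx}\kappa_x\beta_j(x).
$$
Thus $Q_j$ is switched off as a bubble approaches $B_j$.

Let $\cN_n$ be the space of gauge classes of solutions $(A,\Phi,v,\bx)$ of total charge $n$, subject to the following side conditions. First, $\|r\|_{L^2}\le1$ and $|v|\le1$. Second, whenever $m_j<3\kappa_0/4$,
\begin{equation}\label{side}
\bx\cap B_j=\emptyset,\qquad \|w\|_{C^1(B_j)}\le\tfrac1{10}.
\end{equation}
Convergence is as in \S2, with convergence of $v$, and of $\Phi$ away from the bubbles.

The points $(A_0,1,0,\bx)$ form a copy of $F_n$, the {\it vacuum locus}. The side conditions impose no restriction near it. Indeed, at a vacuum point either $m_j>3\kappa_0/4$, or $\bx$ misses $\overline{B_j}$.

We also allow $E_0$, $A_0$, the metric and the system to depend smoothly on a point of a compact manifold $J$. Then $V$ and $V'$ are bundles over $J$, and the vacuum locus is $J\times F_n$.

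\subsection{Compactness}
\begin{prop}\label{compact}
The space $\cN_n$ is compact and metrizable. There is a constant $C$ such that, for all its points and all functions $u$,
\begin{equation}\label{bounds}
\|\Phi\|_{L^\infty}+\|F_A^+\|_{L^\infty}+\|F_A\|_{L^2}\le C,\qquad
\int u^2|\nabla\Phi|^2\le C\int(u^2+|du|^2).
\end{equation}
\end{prop}
\begin{pf}
On a band with $s_j\ne0$, the bound (\ref{side}) and interior regularity for (\ref{semi}) bound $w$ in $C^\infty$ on the support of $Q_j$. Hence $\eta$ is bounded in $C^\infty$. Kato's inequality gives $\Delta|\Phi|\le C|\Phi|$, so $\Phi$ is bounded. Then $F_A^+$ is bounded. By (\ref{index}), so are the energy and the charge of $\bx$. Pairing the second equation of (\ref{eq}) with $u^2\Phi$ gives the last estimate.

Take a sequence in $\cN_n$. We may assume that $\eta$, $v$ and $\bx$ converge. On a ball of small energy use the Coulomb gauge of \cite{U1}. The bound on $F_A^+$ bounds $A$ in $L^p_1$ on a smaller ball, for every $p$. Then (\ref{eq}) bounds all derivatives of $A$ and $\Phi$. So a subsequence converges smoothly away from finitely many points.

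By \cite[Theorem 2.1]{U2}, a connection with $L^2$ curvature on a punctured $4$-ball is of class $L^2_1$ near the puncture in a suitable gauge. Put the limit in Coulomb gauge there. Since $\Phi$ is bounded and $\nabla\Phi\in L^2$, the equations hold weakly across the puncture. The same bootstrapping shows that the limit is smooth.

We must check that the charge $(k,l)$ lost at a point satisfies (\ref{cone}). Energy concentrates while $F^+$ stays bounded, so $\kappa>0$. This settles the points off $\Sigma$. At a point of $\Sigma_i$, lift a small ball to its cyclic cover, rescale it, and cut off the connection near its boundary. We obtain an invariant $SU(2)$-connection on $S^4$, with a metric close to the round one and with $F^+$ uniformly small. By the Weitzenb\"ock formula the coupled Dirac operator has no kernel on positive spinors. So the negative of its equivariant index is an actual representation.

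By excision, each character occurring in the spinors has multiplicity $k+\gamma l$ in this representation, for an integer $\gamma$ depending only on the character. The dimension of the representation is $k+2\alpha_il$ times the order of the cyclic group, so the average of $\gamma$ is $2\alpha_i\in(0,1)$. Thus some $\gamma$ is at most $0$ and some $\gamma$ is at least $1$. By convexity $k\ge0$ and $k+l\ge0$.

Finally, the $m_j$ converge, and $w$ converges in $L^1$. So the equations and the side conditions pass to the limit. Metrizability follows as for the Uhlenbeck space \cite[\S4.4]{DK}.
\end{pf}

\subsection{Smoothness of the Strata}
\begin{prop}\label{smooth}
The vacuum locus has an invariant open neighborhood in $\cN_n$ which is a stratified family over $J$, of dimension $2d(n)+\dim\ker\cD_s$. On this neighborhood $S^1$ acts freely off the vacuum locus.
\end{prop}
\begin{pf}
\step{Step 1, surjectivity.}
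Keep $\bx$ and the point of $J$ fixed. Linearize the equations in $(A,\Phi,v)\in L^p_1\times L^p_2\times V$, with $p>4$. We claim that the linearization is onto at all points near the vacuum locus.

Otherwise there is a sequence converging to a vacuum point, with cokernel elements $(\omega_2,\omega_0,\omega')$ of $L^2$ norm one. Here $\omega_2\in\Omega^+(\mathfrak{su}(E))$, $\omega_0\in\Omega^0(\mathbf H(E_0,E))$ and $\omega'\in V'$. They are smooth by elliptic regularity. For every variation $(\dot A,\dot\Phi,\dot v)$ we have
\begin{equation}\label{weak}
\langle\dot A,d_A^*\omega_2\rangle+\langle\nabla\dot\Phi+\dot A\Phi,\nabla\omega_0\rangle
+\langle\nabla\Phi,\dot A\omega_0\rangle=\mathcal R .
\end{equation}
The term $\mathcal R$ collects the variations of the right sides of (\ref{eq}) and of $\ell_s$, paired with the cokernel element. In $L^2$ norms,
$$
|\mathcal R|\le C\big(\|\dot A\|+\|\dot\Phi\|+\|\nabla\dot\Phi\|+|\dot v|\big).
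$$
Indeed, by (\ref{bounds}) the right side controls $\|\dot w\|_{L^1}$. It controls $\|\dot w\|$ and $\|d\dot r\|$ on the bands where (\ref{side}) holds, since $\nabla\Phi$ is bounded there. It also controls $\dot m_j$, which is a multiple of $\int d\beta_j\wedge\tr(\dot A\wedge F_A)$.

The variation $(0,\omega_0,0)$ in (\ref{weak}) gives $\|\nabla\omega_0\|\le C$. Then (\ref{bounds}) with $u=|\omega_0|$ bounds $|\omega_0||\nabla\Phi|$ in $L^2$. The variation $(d_A^*\omega_2,0,0)$ now gives $\|d_A^*\omega_2\|\le C$. The Weitzenb\"ock formula on $\Omega^+$ involves the curvature of $A$ only through $F_A^+$, so $\|\nabla\omega_2\|\le C$.

By the Kato and Sobolev inequalities, $\omega_0$ and $\omega_2$ are bounded in $L^4$. A subsequence therefore converges weakly in $L^2_1$ away from the bubbles, with no loss of $L^2$ norm. The limit is nonzero and lies in $L^2_1$. It annihilates the image under $\cD_s$ of every variation with $\dot A,\dot\Phi$ supported away from the bubbles. Here the terms containing $\dot s_j$ disappear, because $Q_j$ and $\partial\ell_s/\partial s_j$ vanish at the vacuum. Such variations are dense in $L^2\times L^2_1\times V$, where (\ref{weak}) is continuous. This contradicts the surjectivity of $\cD_s$.

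\step{Step 2, dimensions and orientations.}
Near the vacuum locus $\Phi$ is nonzero somewhere on each component, so the gauge group acts freely. Add the Coulomb condition to the linearization. Up to triangular and compact terms it becomes
$$
D_A\oplus(\nabla^*\nabla+1)\oplus(0:V\to V').
$$
Fix the type of the bundle and the combinatorial type of $\bx$. By Step 1 and (\ref{index}), the solutions form a manifold submersed to $J$. If $\bx=\emptyset$, it has the stated fiber dimension. If $\bx$ has charge $n'\ne0$, it has codimension at least $2d(n')-\dim F_{n'}\ge2$.

The determinant line is $\det D_A\otimes\det V\otimes(\det V')^*$. At the vacuum of charge zero it is $\det\ker\cD_s$, which we orient by the complex structure. The convention of \S2 transports this orientation to every charge.

\step{Step 3, stabilizers.}
Suppose that a sequence of points with nontrivial stabilizers converges to a vacuum point. Their connections are preserved by gauge transformations which are not central on any component, so they are abelian. An abelian curvature form is closed. So the bounds on $\|F\|_{L^2}$ and $\|F^+\|_{L^\infty}$ bound it in $L^4$, and no energy concentrates. Hence $(w,v)\to0$ smoothly on all of $X$. These fields are $S^1$-invariant, because the only weights are $0$ and $1$. The invariant part of $\cD_s$ is invertible, uniformly in $s$. By the inverse function theorem, $(w,v)=0$ eventually.
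\end{pf}

\section{Cutting and Pasting and the Universal Series}

\subsection{Equivariant Integrals}
Let $S^1$ act on a stratified family $N$ over a compact manifold $J$, smoothly on strata and freely off a compact fixed set $F$. Let $a\in H^2(BS^1)$ be the class of the weight one character. Integration along the fibers of $N\times_{S^1}S^{2K-1}\to J\times\C P^{K-1}$, for large $K$, gives a map $H^*_{S^1,c}(N)\to H^*(J)[a]$.

The groups $H^*_{S^1,c}(N\setminus F)=H^*_c((N\setminus F)/S^1)$ vanish in high degrees. So restriction to $F$ becomes an isomorphism when $a$ is inverted. We obtain
$$
I_N:H^*(F)[a^{\pm1}]\to H^*(J)[a^{\pm1}],
$$
which depends only on the germ of $N$ along $F$.

Let $\bL$ be an ordinary line bundle over $J\times X$, with class $\xi$ on the fibers. Take $L_1=\bL\otimes\prod N_i$ and $L_2=\prod N_i^{-1}$; twisting both by one line bundle changes nothing. For a rigid system without bands, write $I_n=I_{\cN_n}$. It has degree $-2d(n)$, and $I_0$ is the identity.

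\begin{lemma}\label{indep}
Rigid systems without bands exist, and $I_n$ does not depend on the system, the metric or $A_0$. It is multiplicative under disjoint union, and natural under base change and fiberwise isometries. Tensoring $\bL$ with a line bundle $\Lambda$ from $J$ replaces $a$ by $a+c_1(\Lambda)$.
\end{lemma}
\begin{pf}
Choose $\iota$ so that $d\mathfrak F_0-\iota$ is onto at every point of $J$. Let $V'$ be the kernel bundle and $\ell$ the $L^2$ projection to it. This system is rigid.

For fixed $\iota$, any rigid $\ell$ identifies $V'$ with the kernel bundle, and the maps $\ell$ which are the identity on the kernel form a convex set. Replacing $(V,\iota,\ell)$ by $(V\oplus V_1,\iota+\iota_1,\ell\oplus\mathrm{id})$ does not change $\cN_n$. So after such an enlargement any two rigid systems lie in one family over $J\times[0,1]$. The same holds for two metrics or two connections $A_0$. Base change shows that the two ends have the same $I_n$.

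For a disjoint union use the sum of two systems. Then $\cN_n$ is, near the vacuum locus, a disjoint union of products. Tensoring with $\Lambda$ twists the $S^1$-space $\cN_n$ by the circle bundle of $\Lambda$, which gives the last assertion.
\end{pf}

A {\it decoration} of $(X,\Sigma)$ consists of $\bL$ and integral classes $h\in H^2(X)$, $p\in H^4(X)$, $p_i\in H^2(\Sigma_i)$. Represent these classes by maps to abelian topological groups $K(\Z,j)$. The maps
$$
\bx\mapsto\sum k_xh(x),\qquad \bx\mapsto\sum k_xp(x),\qquad \bx\mapsto\sum_{x\in\Sigma_i}l_xp_i(x)
$$
define classes $P(h)$, $P(p)$, $P(p_i)$ on $F_n$. They are the slant products of the cycles in Lemma \ref{mu}. That lemma applies to the Borel constructions of $\cN_n$ near the vacuum locus, and on the vacuum locus it gives
\begin{equation}\label{mufix}
\mu(h+p)=-\tfrac14(a+c_1\bL)^2/(h+p)+P(h)+P(p),\qquad
\mu(p_i)=-\tfrac12(a+c_1\bL)/p_i+P(p_i).
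\end{equation}

Let $\Ind\in K(J)$ be the index bundle of $D_{A_0}$ on $L_1L_2^{-1}$, with weight one. By (\ref{index}) its rank is
\begin{equation}\label{rank}
-\xi^2-\xi\cdot\Sigma-\tfrac12(\chi+\sigma)+\tfrac12\sum\chi_i .
\end{equation}
Writing $\mathrm{eu}$ for the equivariant Euler class, define
$$
Z=\frac{\prod_iy_i^{-\xi\cdot\Sigma_i/2}}{\mathrm{eu}(\Ind)}\sum_ny^l\,I_n\Big(\exp\mu\big(h+p+\sum p_i\big)\Big).
$$
The terms of (\ref{mufix}) without $P$ factor out of the sum. Since $\dim F_n\le d(n)$, the remaining $n$-th term is $O(a^{-d(n)/2})$. So, apart from multiples of $\log a$ and $\log y_i$, the logarithm of $Z$ is a Laurent series in $a^{-1}$ with coefficients in $H^{\rm even}(J)[y_i^{\pm1}]$.

\subsection{Rotation of Three Necks}
\begin{theorem}\label{cut}
Let $W_1,W_1'$ be decorated pairs with the same decorated boundary $Y$, and let $W_2,W_2'$ have boundary $-Y$. Then
$$
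Z(W_1\cup W_2)\,Z(W_1'\cup W_2')=Z(W_1\cup W_2')\,Z(W_1'\cup W_2).
$$
\end{theorem}
\begin{pf}
Let $X$ be the disjoint union of $W_1\cup W_2$, $W_1'\cup W_2'$ and a second copy of $W_1\cup W_2$. Permuting the right halves cyclically gives $W_1\cup W_2'$, $W_1'\cup W_2$ and $W_1\cup W_2$. So it suffices to prove that this permutation preserves $Z$. The terms of (\ref{mufix}) without $P$ and the numbers $\xi\cdot\Sigma_i$ are local integrals, so they are preserved. We must treat $\Ind$, and $I_n(\gamma)$ for a polynomial $\gamma$ in the classes $P$. Fix $n$ and an integer $m>d(n)$.

\step{Step 1, the reglued manifolds.}
Let each of the three parts of $X$ contain a neck $Y\times[0,m+1]$, on which the metric, $A_0$ and the decorations are pulled back from the same data on $Y$. Let $B_j$ consist of the three copies of $Y\times(j-\frac14,j+\frac14)$. For $\tau\in\{0,1\}^m$, form $X_\tau$ by cutting along $Y\times\{j\}$ whenever $\tau_j=1$ and regluing by the cyclic permutation. As a decorated pair, $X_\tau$ depends only on $|\tau|=\sum\tau_j$ modulo $3$.

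The cyclic permutation lies in $SO(3)$. Join it to the identity by a path which is constant near its ends. A field $w$ or a source over $B_j$ is a triple of sections over $Y\times(\text{interval})$. As in \cite{Ba}, multiply the triple by this path of matrices. This defines an isomorphism $O_j$ from fields on $X_\tau$ with $\tau_j=0$ to fields on the manifold with $\tau_j=1$. It is an equivariant $L^2$ isometry and is the identity outside $B_j$. We use the $O_j$ to identify the fields on all the $X_\tau$.

\step{Step 2, a cube of systems.}
Given $\iota$, each $X_\tau$ has its expression $\mathfrak F(w)-\mathfrak m(w)\iota v$. Outside the bands these coincide. Over $B_j$ there are two of them, $\mathfrak G^0_j$ and $\mathfrak G^1_j$, according to the value of $\tau_j$. They have the same principal part, because a constant matrix commutes with the principal part in (\ref{semi}). So their difference depends only on $(b,r,dr,v)$, and it has compact support in $B_j$.

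For $\lambda\in[0,1]^m$, let $\mathfrak G_\lambda$ be the expression equal to $(1-\lambda_j)\mathfrak G_j^0+\lambda_j\mathfrak G_j^1$ over each $B_j$. Its linearizations in $w$ form a Fredholm family over $J\times[0,1]^m$. In particular $\Ind$ does not depend on $\tau$. As in Lemma \ref{indep}, choose $\iota$ and $\ell_\lambda$ so that the linearization of $(\mathfrak G_\lambda,\ell_\lambda)$ is bijective over all of $J\times[0,1]^m$.

On $X_\tau$ put $s_j=|\lambda_j-\tau_j|$. The equations $\mathfrak G_\lambda=0$, $\ell_\lambda=0$ are then those of a rigid system, with
$$
Q_j=\mathfrak m(w)^{-1}\big(\mathfrak G_j^{\tau_j}-\mathfrak G_j^{1-\tau_j}\big).
$$
Choose $\varphi=\frac12$ on $(-\infty,\kappa_0/4]$, and call the resulting space of charge $n$ solutions $\cN^\tau$. Scaling $\varphi$ to zero deforms the system to one without bands. So $I_{\cN^\tau}$ is the integral $I_n$ of $X_\tau$.

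\step{Step 3, matching the spaces.}
If $m_j\le\kappa_0/4$, then $\lambda_j=\frac12$ for either value of $\tau_j$, and $w$ determines $(A,\Phi)$ over $B_j$. Applying $O_j$ or its inverse gives an ideal field of the same charge on the manifold with $\tau_j$ changed. Let $C_j\subset\bigsqcup_\tau\cN^\tau$ be the set where both the point and its transform satisfy $m_j\le\kappa_0/4$ and (\ref{side}). On $C_j$ the transform is again a solution. So $C_j$ is a closed set with an equivariant involution which changes $\tau_j$.

Let $U_j\subset C_j$ be the open set where these inequalities are strict and $\bx$ misses $\overline{B_j}$. The conditions defining $C_j$ and $U_j$ involve only the support of $\beta_j$. Hence they are preserved by all the involutions, and the involutions commute where they are defined.

Near the vacuum locus the involutions preserve orientations. To see this, freeze $\lambda$. Then $O_j$ identifies the two Fredholm problems on all fields which are small over the active bands, and the sign comparing the two orientations is locally constant. By cutting off $w$, deform the given solution to a field which equals the vacuum outside small balls disjoint from those bands. There each orientation is, by definition, the product of the complex orientation from the balls and the canonical orientation of the invertible vacuum operator. The map $O_j$ changes neither factor.

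\step{Step 4, cancellation.}
Let $\mathcal Q$ be the quotient of $\bigsqcup\cN^\tau$ by the involutions. The equivalence relation is a finite union of closed graphs. So $\mathcal Q$ is compact Hausdorff, each $\cN^\tau$ embeds in it as a closed subset, and the images of the $U_j$ are open.

A configuration of charge $n$ has fewer than $m$ points, so it misses the support of some $\beta_j$. Thus the $U_j$ cover the vacuum loci. Replace $\mathcal Q$ by an invariant open neighborhood of the image of the vacuum loci which is covered by the $U_j$, and on which Proposition \ref{smooth} and Step 3 apply.

A fiber of $\mathcal Q\to J$ has cohomological dimension at most $2d(n)$. By Mayer--Vietoris, its group $H_c^{2d(n)}$ is generated by classes supported in a single $U_j$. For such a class the integrals over the $\cN^\tau$ are equal in pairs, the two members of a pair differing in $\tau_j$. By (\ref{trace}), the alternating sum of the fiber integrals over the $\cN^\tau$ is therefore zero on $H^*_{S^1,c}(\mathcal Q)$.

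The maps defining the classes $P$ agree at identified vacuum points. So $\gamma$ comes from the fixed set of $\mathcal Q$. After multiplication by a power of $a$ it extends to a class in $H^*_{S^1,c}(\mathcal Q)$. Let $z(|\tau|)$ be the value of $I_n(\gamma)$ on $X_\tau$. We have shown
$$
\sum_\tau(-1)^{|\tau|}z(|\tau|)=0.
$$
The same argument applies starting from either of the other two regluings. So the function $z$ on $\Z/3$ satisfies $(1-S)^mz=0$, where $S$ is the shift. Since $S$ is semisimple, $z$ is constant.
\end{pf}

\subsection{Bordism and the Universal Series}
Now let $J$ be a torus and $c_1(\bL)=\xi+\psi$. Here $\psi=\sum_\nu\hat u_\nu u_\nu$, the $\hat u_\nu$ are a basis of $H^1(J;\Z)$, and $u_\nu\in H^1(X;\Z)$. We also write $p$ and $p_i$ for the integrals of these classes.

\begin{theorem}\label{universal}
There are universal series in $a^{-1}$ such that, whenever all fourfold products of the $u_\nu$ vanish,
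\begin{align*}
Z={}&\s Q^{-\xi^2}\s A^{(\chi+\sigma)/2}\s B^\sigma\exp(\s D\,\xi\cdot h+\s Th^2+\s Up)\\
&\times\prod_i\s R_i^{-\xi\cdot\Sigma_i}\s S_i^{\Sigma_i^2}\s M_i^{-\chi_i/2}\exp(\s H_i\,h\cdot\Sigma_i+\s L_ip_i)
\times\exp\big(\tfrac12\psi^2\zeta/[X]\big),
\end{align*}
where $\zeta=\partial_a\big(-2\xi\log\s Q+\s Dh-\sum_i[\Sigma_i]\log\s R_i\big)$. Moreover
\begin{align*}
a\s Q,\quad \s A/a,\quad \s B,\quad -2\s D/a,\quad -4\s U/a^2,\quad 1+\s T/a^2&\in1+a^{-4}\Q[[a^{-4}]],\\
ay_i^{-1/2}\s R_i,\quad \s S_i,\quad \s M_i/a,\quad -2\s L_i/a,\quad 1+\s H_i/a&\in1+a^{-2}\Q[y_i^{\pm1}][[a^{-2}]].
\end{align*}
\end{theorem}
\begin{pf}
A decoration is now a map from $X$ to $\mathbf B=K(\Z,2)^2\times K(\Z,4)\times(S^1)^{\dim J}$, together with maps $\Sigma_i\to K(\Z,2)$.

Consider a bordism of decorated pairs. Choose a Morse function on the $3$-dimensional submanifolds. Extend it to a Morse function on the $5$-manifold, adding the square of the normal distance near its critical points. Regular level sets are then decorated pairs. Make the decorating maps constant near the critical points. Passing a critical point replaces one standard piece by another. By Theorem \ref{cut}, the change in $\log Z$ depends only on the index of the point and on which submanifold, if any, contains it.

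A cancelling pair of critical points of consecutive indices can be created in a product bordism, on or off each submanifold. So the changes for consecutive indices are opposite. The same is true of $\chi$ and the $\chi_i$. Subtract a linear combination of these from $\log Z$, so that the result vanishes on $S^4$ and on each $(S^4,S^2)$. All the changes are then zero. So the result is an additive bordism invariant with values in a rational vector space.

By the Pontryagin--Thom construction, the bordism group of decorated pairs is
$$
\Omega_4(\mathbf B)\oplus\bigoplus_i\Omega_2\big(\mathbf B\times K(\Z,2)\times BSO(2)\big).
$$
Hence $\log Z$ is a unique linear combination of
\begin{gather*}
\chi,\ \sigma,\ \xi^2,\ \xi\cdot h,\ h^2,\ p;\qquad \chi_i,\ \Sigma_i^2,\ \xi\cdot\Sigma_i,\ h\cdot\Sigma_i,\ p_i;\\
u_\nu u_{\nu'}\cdot\xi,\quad u_\nu u_{\nu'}\cdot h,\quad u_\nu u_{\nu'}\cdot\Sigma_i,
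\end{gather*}
and the fourfold products of the $u_\nu$.

The coefficients of the numbers in the first line define the universal series. They can be computed with $J$ a point. The first six can be computed with $\Sigma=\emptyset$, and the others with only $\Sigma_i$ nonempty. Their leading terms come from $n=0$, by (\ref{mufix}) and (\ref{rank}). The terms of charge $n$ carry an extra factor $y^la^{-d(n)}$, by the degree of $I_n$. This proves the last assertion.

It remains to find the coefficients in the second line, say for $u_1u_2$. They can be computed with the other $u_\nu$ zero, so they are pulled back from a $2$-torus. They vanish at a point of $J$, so they are multiples of $\hat u_1\hat u_2$.

Take $J=T^2$ and $X=T^2\times S^2$, with $u_1,u_2$ now the generators of $H^1(T^2)$. Let each $\Sigma_i$ be empty or a copy of $T^2$. Let $p=p_i=0$ and $\xi=u_1u_2+\xi'$, with $\xi'$ and $h$ pulled back from $S^2$. The series $Z_0$ of the constant family satisfies $\partial_a\log Z_0=u_1u_2\cdot\zeta$.

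Pull this family back by the fiberwise isometry which translates $T^2$ by the point of $J$. This preserves $h$ and $\Sigma$, and $c_1(\bL)$ becomes
$$
\xi+\psi+\hat u_1\hat u_2,\qquad \psi=\hat u_1u_2-\hat u_2u_1 .
$$
Let $Z_\psi$ be the series for the class $\xi+\psi$. Lemma \ref{indep} gives $Z_\psi(a+\hat u_1\hat u_2)=Z_0(a)$. Since $\psi^2=-2\hat u_1\hat u_2u_1u_2$,
$$
\log Z_\psi-\log Z_0=-\hat u_1\hat u_2\,\partial_a\log Z_0=\tfrac12\psi^2\zeta/[X].
$$
As $\xi'$, $h$ and the $\Sigma_i$ vary independently, this determines the remaining coefficients.
\end{pf}

\section{The Wall-Crossing Formula for Embedded Surfaces}

In \S5.1 we express links as residues of $Z$. In \S5.2 we determine the universal series from examples in which a sum of links must vanish. We write $\Res$ for the coefficient of $a^{-1}$, taken after expanding in $h$, $p$ and the $p_i$.

\subsection{Reducible Instantons}
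The first lemma is Kalkman's formula \cite{Ka} for stratified spaces.

\begin{lemma}\label{link}
Let $N\to J$ and $F$ be as in \S4.1, with $J$ closed and oriented. For $\gamma\in H^*(F)[a]$, the pairing of $\gamma$ with the link of $F$ in $N/S^1$ is $\Res\int_JI_N(\gamma)$.
\end{lemma}
\begin{pf}
Choose $K$ so that $a^K\gamma$ extends to a class $\tilde\gamma\in H^*_{S^1,c}(N)$. Let $S^1$ act on $\C^K$ with weight one. By the Thom class property, the required pairing equals that of $\tilde\gamma$ with the link of $F\times0$ in $(N\times\C^K)/S^1$. Since $\tilde\gamma$ has compact support in $N$, the cut-off function defining this link can be deformed linearly to one which depends only on $\C^K$. The pairing becomes the integral of $\tilde\gamma$ over $N\times_{S^1}S^{2K-1}$. This is the coefficient of $a^{K-1}$ in $a^K\int_JI_N(\gamma)$.
\end{pf}

From now on $X$ and the $\Sigma_i$ are connected, and $J$ and $\psi$ are as in \S1.2. Let $Z_{e,\epsilon}$ be the series $Z$ for $c_1(\bL)=\xi+\psi$, with the orientation of $\Sigma_i$ and the number $p_i$ both multiplied by $\epsilon_i$.

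\begin{prop}\label{residue}
Let $b^+=1$. For one of the two homology orientations,
$$
\sum_ny^l\,\delta^n_{e,\epsilon}\Big(\exp\big(h+px+\sum p_ix_i\big)\Big)=\sgn(e,\epsilon)\Res\int_JZ_{e,\epsilon}.
$$
Crossing the wall in the other direction changes the sign. If $b^+=b_1=0$ and the metric is generic, the same formula gives the links in $\Mbar_n(g)$ of the reducibles with $\check\xi\neq0$.
\end{prop}
\begin{pf}
Reversing $\Sigma_i$ exchanges $K_1$ and $K_2$. It preserves $l_i$ and changes the signs of $\epsilon_i$ and $\mu(x_i)$. So by Lemma \ref{sign} we may assume that all $\epsilon_i=+$, and use the orientation $o(e,+)$.

\step{Step 1, a system containing the moduli space.}
Let the wall be crossed at $t=0$. Take as backgrounds the diagonal connections $A_{t,j}$, $j\in J$, whose curvature is harmonic for $g_t$. After reparametrizing the path, $F_0^+=t\omega_t$, where $\omega_t$ spans the diagonal harmonic self-dual forms.

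Let $V_0\cong\C$ be the space of parallel sections of $\mathbf H(E_0,E_0)$; they are diagonal because $F_0\ne0$. Choose a bundle $V_1$ of weight one, with a map to $\Omega^+(L_1L_2^{-1})$ covering the cokernel of $d^+$. Put
$$
V=\R\omega_t\oplus V_0\oplus V_1,\qquad
\ell(w)=\Big(\int r,\ \text{harmonic projection of the diagonal part of }b\Big).
$$
The linearization $\cD$ is onto, and its invariant part is bijective. So this is a system without bands over $[-\delta,\delta]\times J$. Let $\cN$ be its solution space of the relevant charge. Write $v=(v_\omega\omega_t,v_0,v_1)$ and $\mathfrak o=(t+v_\omega,v_1)$. Where $\mathfrak o=0$, equation (\ref{eq}) says that $F_A^+=0$. We claim that near the reducibles
\begin{equation}\label{ident}
\mathfrak o^{-1}(0)/S^1\cong\bigcup_t\Mbar_n(g_t).
\end{equation}

Right multiplication by $V_0$ makes $\mathbf H(E_0,E)$ a complex bundle, on which $\nabla^*\nabla$ is Hermitian. So $v_0$ is a real eigenvalue. Let ideal instantons converge to $(A_{0,j_0},\bx)$. Sections of unit norm and bounded Dirichlet energy are bounded in $L^4$, so they subconverge without loss of norm. Conversely, sections for the limit can be cut off logarithmically near $\bx$. By the minimax principle the eigenvalues converge to those of the limit, whose kernel at $j=j_0$ is $V_0$.

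So for $j$ near $j_0$ there is exactly one small eigenvalue $\lambda(j)$. It is simple over $\C$ and uniformly separated from the rest of the spectrum. Its eigensections with $\int r=0$ form one circle. As the instantons converge and $j\to j_0$, they converge to unit parallel sections.

By first order perturbation theory, the second component of $\ell$ is a nonzero multiple of the gradient of $\lambda(j)$. Locally the operator is a quadratic polynomial in $j$, with uniform relative bounds. Hence $\lambda$ extends holomorphically, with a uniform bound, to a fixed complex neighborhood of $j_0$, and so converges in $C^2$. The limit has a nondegenerate minimum at $j_0$, with Hessian proportional to the $L^2$ metric on harmonic $1$-forms. So $\lambda$ has exactly one critical point near $j_0$, and it is nondegenerate.

This proves (\ref{ident}). It also shows that the equations for $(\Phi,v_0,j)$ are transverse for fixed $(t,A)$. Hence $\mathfrak o$ is transverse to zero at the irreducible points, as the parametrized moduli space is. The $\mu$-classes on the two sides of (\ref{ident}) correspond by Lemma \ref{mu}.

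\step{Step 2, the link.}
Let $\beta$ be an invariant compactly supported function on $\cN$, equal to $1$ near the vacuum locus over $t=0$. The link pairing is the integral, over the free part of $\cN/S^1$, of $-[d\beta]\mu(z)$ times the Thom class pulled back by $\mathfrak o$.

Deform $\mathfrak o$ linearly to $(t,0)$. On the fixed set this deformation is constant. So its zeros meet the support of $d\beta$ in a compact set without fixed points, and the integral is unchanged. By Lemma \ref{link} it equals
$$
\Res\int_J\mathrm{eu}(V_1)\,I_{\cN|_{t=0}}(\mu(z)).
$$
Adding to $\ell$ the projection onto $\ker\cD$ gives a rigid system. By Proposition \ref{smooth} its solutions are cut out transversally in $\cN|_{t=0}$. So its integral is $\mathrm{eu}(\ker\cD)\,I_{\cN|_{t=0}}$. Since $\ker\cD-V_1=\Ind$, summing over the charges gives $\Res\int_JZ$.

The identifications of determinant lines used here involve only $\det D_A$, complex vector spaces, the spaces $H^0,H^1,H^+$ of $X$, and the line of $t$. So the resulting sign does not depend on $n$, $e$ or $\epsilon$, and it is reversed with the direction of crossing. We make it $+1$ by the choice of homology orientation. If $b^+=b_1=0$, omit $t$, $v_\omega$ and $j$ from the argument.
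\end{pf}

\subsection{Determination of the Series}
We use one fact about residues. Let $G$ be a Laurent series in $a^{-1}$.
\begin{quote}
$(*)$ If $\Res\s L_i^mG=0$ for all $m\ge0$, then $G/\partial_a\s L_i$ is a polynomial in $\s L_i$. If $G$ is odd in $a$ and $\Res\s U^mG=0$ for all $m\ge0$, then $G/\partial_a\s U$ is a polynomial in $\s U$.
\end{quote}
To see this, expand the quotient in powers of $\s L_i$ or $\s U$; the residues detect the negative powers. Such a polynomial vanishes if it is $O(a^{-1})$.

We also use three classical theta identities (see \cite[Chapters 21, 22]{WW}; the nome there is our $q^4$). With $\rho=\Theta_1/\Theta_0$ they are
\begin{equation}\label{theta}
(\rho')^2=4f^2(1-U\rho^2+\rho^4),\qquad
\sum_{m,n>0\ \rm odd}mq^{2mn}=f^2,\qquad
q\frac{dU}{dq}=\frac{\theta_4^8}{2f^2}.
\end{equation}

\begin{prop}\label{series}
Put $q=\s Q$. Then
$$
\s A=\frac1f,\qquad \s B=\theta_4,\qquad \s D=\partial_a\s U=-\frac1{2f},\qquad \s T=T,\qquad \s U=U.
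$$
For each $i$, with $R=R^+(y_i)$ and $M=M^+(y_i)$,
$$
\s R_i=R,\qquad \s S_i=\frac{\Theta_0(R)}{\theta_4},\qquad \s M_i=2M,\qquad
\s H_i=\frac{\Theta_0'(R)}{2f\,\Theta_0(R)},\qquad \s L_i=-M.
$$
\end{prop}
\begin{pf}
In Steps 1 and 3, $X$ is a connected sum of copies of $\overline{\C P}{}^2$, with exceptional classes $E_\nu$, and $X\setminus\Sigma$ is simply connected. Either $\Sigma\neq\emptyset$ or $c\ne0$ modulo $2$. So there are no flat connections, and no irreducible ones with holonomy in $O(2)$. For a generic metric the links of all the reducibles in the compact space $\Mbar_n(g)$ therefore add up to zero. By Proposition \ref{residue},
\begin{equation}\label{vanish}
\Res\sum_e(-1)^{e^2}Z_{e,+}=0.
\end{equation}
Each reduction occurs twice in this sum if $\Sigma$ is empty, and once if $\Sigma$ is connected.

\step{Step 1, negative definite manifolds.}
Let $\Sigma=\emptyset$ and $c=\sum c_\nu E_\nu\ne0$, with $c_\nu\in\{0,1\}$. Put $t_\nu=E_\nu\cdot h$. By Theorem \ref{universal}, the sum in (\ref{vanish}) is
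$$
\s Ae^{\s Up}\prod_\nu S_{c_\nu}(t_\nu),\qquad S_c(t)=\s B^{-1}e^{-\s Tt^2}\Theta_c(e^{\s Dt}).
$$
It is odd in $a$. By $(*)$, every Taylor coefficient of $(\s A/\partial_a\s U)\prod S_{c_\nu}(t_\nu)$ is a polynomial in $\s U$.

Now $\s A/\partial_a\s U=-2+O(a^{-4})$, and the linear coefficient of $S_1$ is $-1+O(a^{-4})$. Taking one and then two factors $S_1$ shows that both are constant. So $\s A=-2\partial_a\s U$, and all coefficients of $S_0$ and $S_1$ are polynomials in $\s U$. The leading terms in Theorem \ref{universal} then give
$$
S_0=1+O(t^4),\qquad S_1=-t+\tfrac16\s Ut^3+O(t^5).
$$
The first equation says that $\s B=\theta_4$ and $2\s T=\s D^2\Theta_0''(1)/\theta_4$. The quotient $S_1/S_0$ is $\rho(e^{\s Dt})$. Comparing with the first identity in (\ref{theta}) gives $\s D=-1/2f$ and $\s U=U$. Hence also $\s T=T$.

\step{Step 2, the product of two spheres.}
Let $X=S^2\times S^2$, with factor classes $F$ and $G$, and let $\Sigma=\emptyset$, $c=F+G$. Fix $k$. For a product metric with either factor sufficiently small, the Uhlenbeck space is empty. Indeed, for such a polarization a semistable bundle restricts to a semistable bundle on the general fiber \cite[Chapter 6]{Fr}, and $\C P^1$ has no semistable rank two bundle of odd degree.

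So the terms for the walls $\xi=mF-nG$, with $m,n>0$ odd, add up to zero. They are all crossed in the same direction, and $e^2$ is even. Take the part linear in $h$, with $F\cdot h=1$ and $G\cdot h=0$. By the second identity in (\ref{theta}),
$$
\Res\ \s A^2\s Df^2e^{\s Up}=0.
$$
So $\s A^2\s Df^2/\partial_a\s U=\s Af=1+O(a^{-4})$ is a polynomial in $\s U$. Hence $\s A=1/f$ and $\partial_a\s U=-1/2f$.

\step{Step 3, the exceptional sphere.}
Drop the index $i$. Let $X=\overline{\C P}{}^2$, let $\Sigma$ be the exceptional sphere, and let the first Chern class be $cE_1$ with $c=0$ or $1$. Put $t=E_1\cdot h$ and $p=0$. The sum in (\ref{vanish}) is $e^{\s Lp_1}G_c(t)$, where
$$
G_c(t)=\frac{\s A}{\s B\s S\s M}\,e^{\s Ht-\s Tt^2}\,\Theta_c(\s Re^{\s Dt}).
$$
(Compare the blow-up equations with a surface defect in \cite{JN}.) By $(*)$, the Taylor coefficients of $G_c/\partial_a\s L$ are polynomials in $\s L$. Up to $O(a^{-2})$,
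$$
\Theta_0(\s R)=1,\qquad \Theta_0'(\s R)=0,\qquad \Theta_1(\s R)=-y^{-1/2},\qquad \Theta_1'(\s R)=y^{-1/2}.
$$
The constant terms in $t$ therefore give
\begin{equation}\label{const}
G_0(0)=-2\partial_a\s L,\qquad G_1(0)=2y^{-1/2}\partial_a\s L.
\end{equation}
Hence $\rho(\s R)=-y^{-1/2}$, that is, $\s R=R$. The linear terms give
$$
\s H+\s D\,\frac{\Theta_0'(R)}{\Theta_0(R)}=0,\qquad \s H+\s D\,\frac{\Theta_1'(R)}{\Theta_1(R)}=-\s L.
$$
The first equation determines $\s H$. The difference is $\s L=-\s D\rho'(R)/\rho(R)$. By (\ref{theta}), $\s L^2=y+y^{-1}-U$. So $\s L=-M$.

Finally, take the connected sum of two copies of this pair, with $c=0$ and $h=0$. The surface is a sphere in the class $E_1+E_2$. In the same way,
$$
\frac{\s A}{\s M}\Big(\frac{\Theta_0(R)}{\s B\s S}\Big)^2=-2\partial_a\s L.
$$
Comparing with (\ref{const}) gives $\s S=\Theta_0(R)/\theta_4$ and $\s M=-\s A/(2\partial_a\s L)$. Since $2\s L\,\partial_a\s L=-\partial_a\s U=\s A/2$, we get $\s M=-2\s L=2M$.
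\end{pf}

\subsection{The Proof of Theorem \ref{main}}
\begin{pf}
Since $b^+=1$, we have $(\chi+\sigma)/2=2-b_1$. Fourfold products of classes in $H^1(X)$ vanish, as noted in \cite{Mu}: otherwise the pairwise products would span a subspace of signature $(3,3)$. So Theorem \ref{universal} applies to $Z_{e,\epsilon}$. Substitute it and Proposition \ref{series} into Proposition \ref{residue}.

If $\epsilon_i=+$, the factor belonging to $\Sigma_i$ is $\Delta_i$. If $\epsilon_i=-$, we must change the signs of $[\Sigma_i]$ and $p_i$ and multiply by $(-1)^{\xi\cdot\Sigma_i+\chi_i/2}$. We have
$$
\Theta_0(-1/R)=\Theta_0(R),\qquad \Theta_0'(-1/R)=-\Theta_0'(R).
$$
So these changes amount to replacing $(R^+,M^+)$ by $(R^-,M^-)$, both in $\Delta_i$ and in $\zeta$.

It remains to change variables from $a$ to $q$. From $\partial_aU=-1/2f$ and the third identity in (\ref{theta}), we get $q\,da/dq=-\theta_4^8/f$. Since $q=a^{-1}+\cdots$, it follows that
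$$
\Res G=\operatorname{Coeff}_{q^0}\Big[\frac{\theta_4^8}f\,G\Big],\qquad
\partial_a=-\frac f{\theta_4^8}\,q\frac d{dq}.
$$
The first formula turns $\s A^{2-b_1}\s B^\sigma$ into $f^{b_1-3}\theta_4^{\sigma+8}$. The second turns the class $\zeta$ of Theorem \ref{universal} into that of Theorem \ref{main}.
\end{pf}

\begin{remark}
The following example, which is not used in the proof, checks the signs. Take $X=S^2\times S^2$, $c=F+G$ and $\Sigma=F$. Neither ruling carries a flat connection of the required type, so the terms for all the walls should add up to zero. For the insertion $x_1^j$ the dimension forces $j$ to be odd. Summing over $\xi=mF-nG$ and both signs $\epsilon$, the theorem gives the constant term of
$$
-\frac{\theta_4^8}{2f^3}\,M^{j-1}\sum_{m,n>0\ \rm odd}q^{2mn}(R^n-R^{-n}).
$$
By the Fourier series of Jacobi's function $\operatorname{sn}$, the sum equals $f\rho(R)=-fy^{-1/2}$. The expression is thus $q\,dU/dq$ times a polynomial in $U$, and its constant term does vanish.
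\end{remark}

\end{document}
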